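\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\skw}{skw}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\it #1}.}
\allowdisplaybreaks

\begin{document}

\noindent{\LARGE\bf Eulerian thermo-visco-elastodynamics of compressible simple
materials: global weak solutions without hyper-viscosity\par}

\bigskip
\begin{center}
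Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\small{\bf Abstract.}
Global weak solutions with large data are constructed for the three-dimensional,
spatially periodic dynamics of compressible heat-conducting solids with
Kelvin--Voigt or Jeffreys rheology. The viscous stress is linear in the strain
rate, and there is no multipolar viscosity, stress diffusion, or strain gradient.
The elastic strain is convected either by the Zaremba--Jaumann derivative or by the
exact finite-strain kinematics. The free energy may be nonconvex and may couple
temperature with both volume and shear. Viscosity, heat conductivity, and creep may
depend on density, strain, and temperature. Apart from smoothness, isotropy of the
free energy, and thermodynamic sign conditions, the constitutive laws are restricted
only at extreme states. The Navier--Stokes--Fourier system with density-dependent
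transport coefficients is included. The proof tests the momentum equation by an
algebra of sequences that is closed under singular integrals. This gives, at almost
every point, a static force balance for the oscillations, from which we deduce that
none can develop.\par}

\section{Introduction}

A solid that creeps for a long time forgets its reference configuration. It is then
natural to describe it in the {\it Eulerian frame} by its density, velocity, elastic
strain, and temperature, as is done in geodynamics. For a {\it simple material},
whose stress involves only the first gradient of the velocity, the physical
estimates put this gradient in $L^2$ at best. They give no compactness of the
density or the strain, although the stress and the entropy depend nonlinearly on
both.

Roub\'\i\v cek \cite{Rou} proved convergence of the backward Euler scheme, and hence
existence of solutions, for such a model after adding a {\it hyper-viscosity} with
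the potential $|\nabla^2v|^p$, $p>3$. This term makes the velocity Lipschitz in
space, so that Sobolev regularity of the density and the strain propagates. The
Lagrangian theory of thermo-viscoelasticity \cite{MR,BFK} depends in a similar way
on second gradients of the deformation. Our aim is to solve the full anisothermal
Eulerian problem without any such term.

The large-data results that we know without regularization each omit part of the
coupling. For incompressible isothermal rate-type fluids they are due to Lions and
Masmoudi \cite{LM}, Masmoudi \cite{Mas}, and Bul\'\i\v cek, Los, and M\'alek
\cite{BLM}. Heat conduction was recently added for incompressible Giesekus fluids
in \cite{BLW}; see also \cite{WXY} for small energies and \cite{Win} for small
strains. Compressible models were treated with stress diffusion \cite{BFM} or with
a spherical extra stress \cite{LP}. Without shear elasticity there is the theory of
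Lions, Feireisl, Novotn\'y, and Petzeltov\'a \cite{Lio,FNP,FN}. It rests on the
effective viscous flux, which requires an isotropic viscosity independent of the
density. Small anisotropy is covered by \cite{BJ}, arbitrary anisotropy without
inertia by \cite{BB}, and density-dependent viscosities linked by the
Bresch--Desjardins relation by \cite{BD,BVY}.

The main result, Theorem~\ref{thm}, has the following features:
\begin{itemize}
\item[$\rhd$] it treats inertia, compressibility, shear elasticity, creep, and heat
conduction together, for a simple material and large data;
\item[$\rhd$] it covers both the linearized convective kinematics of \cite{Rou} and
exact finite strains, and creep may be absent;
\item[$\rhd$] it needs no convexity of the stored energy and no special form of the
thermal coupling: on a compact range of states, any smooth isotropic free energy
with positive heat capacity is allowed (Remark~\ref{rem-general});
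\item[$\rhd$] the viscosity tensor and the conductivity may depend on the whole
state, which appears to be new even for heat-conducting compressible fluids
(Remark~\ref{rem-nsf}).
\end{itemize}
Some things are lost in comparison with \cite{Rou}. The balances of entropy and total
energy are obtained as inequalities. The domain is a torus or a box
(Remark~\ref{rem-box}). The stored energy must grow like a power of the density under
extreme compression, the shear modulus must vanish at vacuum, and the conductivity
must grow with temperature. We make no claim about the backward Euler scheme.

The main new tool is in Steps~3 and~6 of the proof. Sequences with a bounded
convective time derivative form an algebra, and Calder\'on's commutator estimate
shows that Riesz transforms preserve it. Inertia contributes nothing to the
oscillations when tested by this algebra. The algebra is also large enough to capture
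that part of the velocity gradient which acts on the density and the strain. In place
of the scalar identity for the effective viscous flux we thus get a complete elliptic
system, resembling a cell problem of stochastic homogenization.

Several other ideas are borrowed. Test functions built from transported quantities,
and commutator estimates for them, come from \cite{Lio,FNP}. Oscillations are
measured by a defect of energy in \cite{LM,BB}, and such defects are propagated with
unbounded Gronwall coefficients in \cite{LM,Mas,BLM}. The entropy formulation and the
compactness argument for temperature follow \cite{FN}.

Section~\ref{sec-model} presents the model, Section~\ref{sec-scheme} an
approximation that leaves the transport equations free of diffusion, and
Section~\ref{sec-anal} its analysis. The main notation is listed in Table~1.

\begin{center}\small
\begin{tabular}{|ll|ll|}\hline
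$\varrho$ & mass density & $\psi$, $\mathscr E$ & free and internal energy\\
$v$ & velocity, $(\nabla v)_{ij}=\partial_jv_i$ & $\eta$ & entropy\\
$e(v)$ & strain rate $\sym\nabla v$ & $\mathscr T$, $\Sigma$ & conservative and total stress\\
$E$ & deviatoric elastic strain & $\mathbb D$, $\kappa$ & viscosity tensor, heat conductivity\\
$z$ & mechanical state $(\varrho,E)$ & $\mathscr R$ & creep rate\\
$\theta$ & temperature & $g$ & gravity acceleration\\ \hline
\end{tabular}

\smallskip{\sl Table 1.} Notation.
\end{center}

We put $\Omega=(\R/\mathbb Z)^3$, $I=[0,T]$ with any $T>0$, and $Q=I\times\Omega$.
The subscripts $\varrho,E,\theta$ denote partial derivatives, and
$s^\pm=\max(\pm s,0)$. The convective derivative is the distribution
$\dot f=\partial_tf+\dv(fv)-f\dv v$. Generic positive constants are written $c$, $C$.
We fix a smooth nondecreasing function $\omega$ with $\omega=0$ on $(-\infty,1]$ and
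$\omega=1$ on $[2,\infty)$.

\section{Convective model of a simple material}\label{sec-model}

\subsection{The system and its energetics}

The mechanical state is $z=(\varrho,E)\in Z:=(0,\infty)\times\mathbb E$. For
{\it solids}, $\mathbb E$ is the space of symmetric trace-free $3\times3$ matrices.
For {\it fluids}, $\mathbb E=\{0\}$. The free energy per actual volume
$\psi(z,\theta)$ is isotropic in $E$, so $\psi_E\in\mathbb E$ commutes with $E$. It
determines
\[
\eta=-\psi_\theta,\qquad \mathscr E=\psi+\theta\eta,\qquad
\mathscr T=\psi_E+(\psi-\varrho\psi_\varrho)\mathbb I .
\]
With $\mathbb D$, $\kappa$, and $\mathscr R\in\mathbb E$ given functions of
$(z,\theta)$, the system is
\begin{subequations}\label{sys}\begin{align}
&\partial_t\varrho+\dv(\varrho v)=0,\label{sys-a}\\
&\partial_t(\varrho v)+\dv(\varrho v\otimes v)=\dv\Sigma+\varrho g,
&&\Sigma=\mathscr T+\mathbb De(v),\label{sys-b}\\
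&\dot E=\mathscr A(E)\nabla v-\mathscr R,\label{sys-c}\\
&\theta\big(\partial_t\eta+\dv(\eta v)\big)=\dv(\kappa\nabla\theta)+\xi,
&&\xi=\mathbb De(v):e(v)+\psi_E:\mathscr R,\label{sys-d}
\end{align}\end{subequations}
with initial data $z_0=(\varrho_0,E_0)$, $v_0$, $\theta_0$. The linear map
$\mathscr A(E):\R^{3\times3}\to\mathbb E$ is assumed to be smooth in $E$ with
\begin{equation}\label{ass-A}
|\mathscr A(E)|\le C(1+|E|),\qquad
X:\mathscr A(E)L=X:L\quad\text{whenever $X\in\mathbb E$ commutes with $E$.}
\end{equation}

The two examples of interest have the form
\[
\mathscr A(E)L=f({\rm ad}_E)\dev\sym L+(\skw L)E-E\skw L,
\qquad {\rm ad}_EX=EX-XE .
\]
The choice $f=1$ gives the {\it Zaremba--Jaumann} derivative. Then \eqref{sys} is the
system of \cite{Rou} without hyper-viscosity, for a homogeneous body, in which the
trace of the elastic strain equals $\ln(\varrho_{\rm ref}/\varrho)$. The choice
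$f(s)=s\coth s$ gives {\it exact finite strains}, cf.\ \cite{XBM}. Indeed, let the
unimodular elastic Cauchy--Green tensor obey
$\dot B=L_0B+BL_0^\top-2\mathscr RB$, where $L_0=\nabla v-\frac13(\dv v)\mathbb I$
and $\mathscr R$ commutes with $B$. Differentiating the Hencky strain
$E=\frac12\ln B$ in an eigenbasis yields \eqref{sys-c}. Both examples satisfy
\eqref{ass-A}, because ${\rm ad}_E$ is self-adjoint and $f$ is even, analytic, of at
most linear growth, with $f(0)=1$.

For $h\in C^1(Z)$ we define $|h|_1$ and matrices $B_h$, $F_h$ by
\[
|h|_1=|h|+\varrho|h_\varrho|+(1+|E|)|h_E|,\qquad
B_h:L=h_E:\mathscr A(E)L-\varrho h_\varrho\tr L,\qquad F_h=B_h+h\mathbb I .
\]
Thus $|B_h|+|F_h|\le C|h|_1$. Along smooth solutions,
\begin{equation}\label{renorm}
\partial_th(z)+\dv(h(z)v)=F_h:\nabla v-S_h,\qquad S_h=h_E:\mathscr R .
\end{equation}
For $h=\varrho$ we have $F_h=0$, and \eqref{ass-A} gives $F_\psi=\mathscr T$. Hence
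\begin{equation}\label{gibbs}
\partial_t\mathscr E+\dv(\mathscr Ev)=\mathscr T:\nabla v-S_\psi
+\theta\big(\partial_t\eta+\dv(\eta v)\big).
\end{equation}
Together with \eqref{sys-b} and \eqref{sys-d}, this gives the energy balance
$\frac{\rm d}{{\rm d}t}\int_\Omega(\frac12\varrho|v|^2+\mathscr E)
=\int_\Omega\varrho g\cdot v$.

\subsection{The free energy and the weak formulation}

We split the free energy into a part $\varphi$ that dominates at extreme deformations
and a general remainder $\phi$:
\begin{equation}\label{ansatz}
\psi(z,\theta)=\varphi(z)+\phi(z,\theta),\qquad \varphi=P+w,\qquad
P=a_0\varrho^\gamma,\qquad w=G(\varrho)W(E),
\end{equation}
with $a_0>0$ and with $W$, $\phi$ isotropic. Accordingly
$\mathscr T=\mathscr T_0+\mathscr T_1$, where $\mathscr T_1=F_\phi$ and
\[
\mathscr T_0=F_\varphi=G\,W'(E)-p\,\mathbb I,\qquad
p=(\gamma-1)P+(\varrho G'-G)W .
\]
Note that the pressure $p$ has no sign.

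Vacuum is not excluded, and there the strain has no meaning. We set $E=0$ where
$\varrho=0$. We call $h\in C^1(Z)$ {\it admissible} if
$|h|_1\le C\min(1,\sqrt\varrho)$. For such $h$, the quantities $h$, $B_h$, $F_h$,
$S_h$ are set to zero at vacuum. So are $\varphi$, $\mathscr T_0$, and
$\psi_E:\mathscr R$. The exponents $\alpha$, $\beta$ below are those of
\eqref{ass}.

\begin{definition}[Weak solutions]\label{def}
A weak solution of \eqref{sys} is a quadruple $(\varrho,v,E,\theta)$ with
$\varrho\ge0$ and $\theta>0$ a.e., with
\begin{equation}\label{class}
\varrho|v|^2+\varphi(z)+\theta^{1+\alpha}\in L^\infty(I;L^1(\Omega)),\qquad
v,\ \ln\theta,\ \theta^{\beta/2}\in L^2(I;H^1(\Omega)),
\end{equation}
and with the following properties. Equations \eqref{sys-a}, \eqref{sys-b}, and
\eqref{renorm} for every admissible $h$ hold in distributions, with the initial
values $\varrho_0$, $\varrho_0v_0$, and $h(z_0)$. For all smooth $\zeta\ge0$ with
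$\zeta(T)=0$,
\begin{equation}\label{entropy}
\int_Q\Big(\frac\xi\theta+\kappa|\nabla\ln\theta|^2\Big)\zeta
+\eta\,\partial_t\zeta+(\eta v-\kappa\nabla\ln\theta)\cdot\nabla\zeta
\le-\int_\Omega\eta(z_0,\theta_0)\zeta(0).
\end{equation}
For a.a.\ $t\in I$,
\begin{equation}\label{energy}
\int_\Omega\Big(\frac\varrho2|v|^2+\mathscr E\Big)(t)\le
\int_\Omega\Big(\frac{\varrho_0}2|v_0|^2+\mathscr E(z_0,\theta_0)\Big)
+\int_0^t\!\!\int_\Omega\varrho g\cdot v .
\end{equation}
\end{definition}

\begin{remark}[{\sl Consistency}]
By truncation and dominated convergence, \eqref{renorm} extends to
$h=\zeta(\varrho)E_{ij}$ with $\zeta\in C_c^1(0,\infty)$. This is \eqref{sys-c}
wherever there is matter. Moreover, a smooth weak solution with $\varrho,\theta>0$
that attains the data is classical. Indeed, the excess entropy production
$\sigma\ge0$ in \eqref{entropy} satisfies $\int_Q\theta\sigma\le0$ by \eqref{gibbs}
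and \eqref{energy}.
\end{remark}

\section{Spectral semi-discretization of \eqref{sys}}\label{sec-scheme}

Our argument uses \eqref{renorm} for nonconvex $h$, so we avoid diffusion in the
equations for $\varrho$ and $E$. We combine a spectral viscosity, in the spirit of
Tadmor \cite{Tad}, with a damping of large states; cf.\ \cite{BB} for damping in the
continuity equation.

Let $J_n$ and $N_n$ be the Fourier multipliers with the symbols
$\cos(\frac\pi2\omega(|k|/n))$ and $\sin(\frac\pi2\omega(|k|/n))$, $k\in\mathbb Z^3$.
Then $J_n^2+N_n^2=1$. The range $V_n$ of $J_n$ on real vector fields is
finite-dimensional, and $J_n$ is injective on it. For $0<\eps\le1$ we seek
$u:I\to V_n$, $z$, and $\theta$ such that, with $v=J_nu$,
\begin{subequations}\label{sch}\begin{align}
&\dot\varrho=-\varrho\dv v-\eps\varphi\varrho,\qquad
\dot E=\mathscr A(E)\nabla v-\mathscr R_n-\eps\varphi E,\label{sch-a}\\
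&\int_\Omega\varrho(\dot v-g)\cdot J_ny+\Sigma:\nabla J_ny
+\nabla N_nu:\nabla N_ny=0\qquad\text{for all }y\in V_n,\label{sch-b}\\
&\theta\big(\partial_t\eta+\dv(\eta v)\big)=\dv(\kappa\nabla\theta)+\xi_n,\qquad
\xi_n=\mathbb De(v):e(v)+(\psi_E:\mathscr R_n)^++\tfrac1n .\label{sch-c}
\end{align}\end{subequations}
Here $\mathscr R_n(t)=\mathscr R(z(t),\theta((t-\frac1n)^+))$ uses a delayed
temperature. All terms in \eqref{sch-b} vanish for $y\perp V_n$, so it holds for
every $y\in H^1(\Omega)$.

The initial data $z_0^\eps,v_0^\eps,\theta_0^\eps$ are smooth, with
$\varrho_0^\eps,\theta_0^\eps>0$ and $v_0^\eps$ a trigonometric polynomial. We take
$n$ so large that $J_nv_0^\eps=v_0^\eps=:u(0)$. As $\eps\to0$, we require
$\varrho_0^\eps\to\varrho_0$ in $L^\gamma$, $\theta_0^\eps\to\theta_0$ in
$L^{1+\alpha}$, and
\[
\sqrt{\varrho_0^\eps}\,v_0^\eps\to\sqrt{\varrho_0}\,v_0,\qquad
\sqrt{G(\varrho_0^\eps)}\,E_0^\eps\to\sqrt{G(\varrho_0)}\,E_0\qquad\text{in }L^2 .
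\]
Under the assumptions below, the initial momentum, energy, entropy, and $h(z_0^\eps)$
for admissible $h$ then converge in $L^1$.

For \eqref{sch}, the identities \eqref{renorm} and \eqref{gibbs} hold with
\begin{equation}\label{Sh}
S_h=h_E:\mathscr R+\eps\varphi\,(\varrho h_\varrho+E:h_E)
\end{equation}
and with $\mathscr R_n$ in place of $\mathscr R$. The limit $n\to\infty$ will be an
{\it $\eps$-solution}. By this we mean Definition~\ref{def} for the data
$z_0^\eps,v_0^\eps,\theta_0^\eps$ with three changes: $S_h$ is given by \eqref{Sh};
the terms $-\eps\varphi\varrho$ and $-\eps\varphi\varrho v$ are added to the
right-hand sides of \eqref{sys-a} and \eqref{sys-b}; and $C\eps$ is added to the
right-hand side of \eqref{energy}, with $C$ independent of $\eps$.

\section{Analysis of the scheme \eqref{sch}}\label{sec-anal}

\subsection{Assumptions}

Let $W$ be smooth. Let $G$ be smooth and nondecreasing, with $G(\varrho)=\varrho$ on
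some interval $[0,\varrho_*]$, $\varrho_*>0$, and constant for large $\varrho$. Let
$\phi,\mathbb D,\kappa,\mathscr R$ be smooth on $Z\times(0,\infty)$. We assume that
$\phi,\mathbb D,\kappa$ do not depend on $E$ for $\varrho\le\varrho_*$, and that
$\phi,\eta,\mathscr T_1,\mathbb D,\kappa$ extend continuously to $\varrho\ge0$,
$\theta\ge0$. The tensor $\mathbb D$ is a symmetric operator on symmetric matrices.
With $|\cdot|_1$ taken at fixed $\theta$, we require
\begin{subequations}\label{ass}\begin{align}
&c|E|^2\le W(E)\le W'(E):E,\qquad |W'(E)|\le C|E|,\label{ass-W}\\
&|\phi|_1+|\mathscr T_1|_1+\theta|\eta|\le C(1+\varphi^{1/2}+\theta^{1+\alpha}),
\label{ass-phi}\\
&|\eta|_1\le C(1+\varphi^{1/2}+\theta^\alpha),\qquad
\theta\eta_\theta\ge c\,\theta^\alpha,\label{ass-eta}\\
&\mathbb De:e\ge c|e|^2,\qquad |\mathbb D|_1\le C,\qquad
c(1+\theta^\beta)\le\kappa\le C(1+\theta^\beta),\label{ass-D}\\
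&\psi_E:\mathscr R\ge0,\quad\ |\mathscr R|\le C(1+|E|),\quad\
\partial_z\mathscr R\text{ is bounded on }K\times(0,\infty)
\text{ for compact }K\subset Z.\label{ass-R}
\end{align}\end{subequations}
For the data we assume $g\in L^\infty(Q)$, $\varrho_0\ge0$, $\theta_0\ge0$, and
\begin{equation}\label{ass-data}
\varrho_0|v_0|^2+\varphi(z_0)+\theta_0^{1+\alpha}\in L^1(\Omega),\qquad
\int_\Omega\varrho_0>0,\qquad
\int_\Omega\eta(z_0,\theta_0)>\eta_*:=\sup_z\eta(z,0).
\end{equation}
If the third law of thermodynamics holds, i.e.\ $\eta(\cdot,0)=0$, the last condition
only says that $\theta_0\not\equiv0$.

The following consequences will be used without further comment:
\begin{gather*}
|w|_1\le C(1+w),\qquad |\varphi|_1+|p|_1\le C(1+\varphi),\qquad
|\varphi_E|^2\le C\varphi,\qquad \varrho w_\varrho+E:w_E\ge w,\\
c(\varphi+\theta^{1+\alpha})-C\le\mathscr E\le C(1+\varphi+\theta^{1+\alpha}).
\end{gather*}
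The lower bound on $\mathscr E$ comes from $\mathscr E_\theta=\theta\eta_\theta$.

\subsection{Stability and convergence}

\begin{theorem}[Global weak solutions]\label{thm}
Let \eqref{ass-A}, \eqref{ansatz}, and the assumptions of Section~4.1 hold with
\[
\alpha>0,\qquad \beta\ge\tfrac43(1+\alpha),\qquad
\gamma\ge2\ \text{ for solids},\qquad \gamma>\tfrac32\ \text{ for fluids}.
\]
Then:
\begin{itemize}
\item[\rm(i)] For small $\eps$ and all $n\ge n_0(\eps)$, the scheme \eqref{sch} has a
solution on $I$. It is bounded in the spaces \eqref{class} independently of $n$ and
$\eps$.
\item[\rm(ii)] Let $n\to\infty$ and then $\eps\to0$, along suitable subsequences. In
both limits, $v$ converges weakly in $L^2(I;H^1(\Omega))$, $\varrho$ and $\theta$
converge a.e.\ in $Q$, and $E$ converges a.e.\ where the limit density is positive.
\item[\rm(iii)] The final limit is a weak solution of \eqref{sys} in the sense of
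Definition~\ref{def}. In particular, such a solution exists for every $T>0$ and all
data satisfying \eqref{ass-data}.
\end{itemize}
\end{theorem}

\begin{proof}
Steps 1 and 2 prove (i). Steps 3--10 treat the two limit passages simultaneously.

\step{Step 1: A-priori estimates}
Consider a solution of \eqref{sch} on a subinterval $[0,t_1]$ of $I$, with $u$
Lipschitz in time and $z,\theta$ classical. Testing \eqref{sch-b} by $u$ and adding
\eqref{gibbs}, we get
\begin{multline}\label{en-n}
\frac{\rm d}{{\rm d}t}\int_\Omega\Big(\frac\varrho2|v|^2+\mathscr E\Big)
+\int_\Omega|\nabla N_nu|^2
+\eps\varphi\Big(\frac\varrho2|v|^2+\varrho\psi_\varrho+E:\psi_E\Big)\\
=\int_\Omega\varrho g\cdot v+(\psi_E:\mathscr R_n)^-+\frac1n .
\end{multline}
Here
\begin{equation}\label{en-err}
\varphi(\varrho\psi_\varrho+E:\psi_E)\ge\varphi^2-\varphi|\phi|_1
\ge\tfrac12\varphi^2-C(1+\theta^{2+2\alpha}),\qquad
|\psi_E:\mathscr R_n|\le C(1+\varphi+\theta^{1+\alpha}).
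\end{equation}
Put $X(t)=\sup_{[0,t]}\int_\Omega(1+\varrho|v|^2+\varphi+\theta^{1+\alpha})$ and
$Y(t)=\int_0^t\!\int_\Omega\theta^{2+2\alpha}$. Gronwall's inequality gives
$X\le C_0(1+\eps Y)$.

Dividing \eqref{sch-c} by $\theta$ and integrating, we obtain
\begin{equation}\label{ent-n}
\int_0^t\!\!\int_\Omega\kappa|\nabla\ln\theta|^2\le
\int_\Omega\eta(t)-\int_\Omega\eta(0)\le CX(t).
\end{equation}
By Poincar\'e's inequality, this bounds $\theta^{\beta/2}$ in $L^2(0,t;H^1)$ in terms
of $X(t)$. Moreover,
\begin{equation}\label{interp}
\int_\Omega\theta^{\beta+\frac23(1+\alpha)}\le
\|\theta^{\beta/2}\|_{L^6}^2\Big(\int_\Omega\theta^{1+\alpha}\Big)^{2/3},
\qquad \beta+\tfrac23(1+\alpha)\ge2+2\alpha .
\end{equation}
So $Y\le\Lambda(X)$ with a nondecreasing $\Lambda$ independent of $n$ and $\eps$. If
$\eps\Lambda(3C_0)\le1$, then $X\le3C_0$ implies $X\le2C_0$. By continuity,
$X\le2C_0$ throughout. Now \eqref{en-n} bounds $\nabla N_nu$ in $L^2(Q)$ and gives
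\begin{equation}\label{est-eps}
\eps\int_Q\varphi^2+\varphi\varrho|v|^2\le C,\qquad\text{hence}\qquad
\|\eps\varphi\varrho\|_{L^{2\gamma/(\gamma+1)}(Q)}\le C\eps^{(\gamma-1)/(2\gamma)},
\end{equation}
because $\varrho\le C\varphi^{1/\gamma}$.

Next, add \eqref{sch-b} tested by $u$ and \eqref{renorm} for $h=\varphi$. Since
$-S_\varphi\le C(1+\varphi)$,
\[
\frac{\rm d}{{\rm d}t}\int_\Omega\Big(\frac\varrho2|v|^2+\varphi\Big)
+c\|e(v)\|_{L^2}^2\le C+\|\mathscr T_1\|_{L^2}\|e(v)\|_{L^2}.
\]
The stress $\mathscr T_1$ is bounded in $L^2(Q)$ by \eqref{ass-phi} and
\eqref{interp}. By Korn's inequality, so is $\nabla v$, and hence also $\nabla u$,
as $\|\nabla u\|_{L^2}^2=\|\nabla v\|_{L^2}^2+\|\nabla N_nu\|_{L^2}^2$. For small
$\eps$, \eqref{est-eps} keeps the total mass above $\frac12\int_\Omega\varrho_0$. The
mean $v_\Omega$ of $v$ satisfies
$|v_\Omega|\int_\Omega\varrho\le\int_\Omega\varrho|v|
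+\|\varrho\|_{L^{6/5}}\|v-v_\Omega\|_{L^6}$. Thus $v$ is bounded in $L^2(I;H^1)$.

It remains to bound $\ln\theta$. By \eqref{ent-n} and \eqref{ass-data}, there is
$\sigma>0$ with $\int_\Omega\eta(t)\ge\eta_*+2\sigma$ for small $\eps$. Also $\eta$
is bounded in $L^\infty(I;L^q)$ for some $q>1$. Therefore
$|\{\eta(t)>\eta_*+\sigma\}|\ge2c$. Choose $R$ with
$|\{\varphi+\theta>R\}|\le c$ at all times. By uniform continuity there is
$\theta_*>0$ such that $\eta\le\eta_*+\sigma$ whenever $\varphi\le R$ and
$\theta\le\theta_*$. Hence $|\{\theta_*\le\theta(t)\le R\}|\ge c$. Now \eqref{ent-n}
and Poincar\'e's inequality bound $\ln\theta$ in $L^2(I;H^1)$.

\step{Step 2: Existence of a solution to \eqref{sch}}
Suppose the solution is known up to $t_0\ge0$, with $z$ of class $C^2$ and $\theta$ of
class $C^{2,1/2}$ in space. On $[t_0,t_0+t_*]$ with $t_*\le1/n$, the delayed
temperature is known. Prescribe there a Lipschitz function $u$ with the given initial
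value and $|u-u(t_0)|\le1$.

We solve \eqref{sch-a} along characteristics. The damping has a favourable sign and
the other terms grow at most linearly, so $\varrho$ and $|E|$ are bounded.
Consequently $\varrho$ is also bounded below. Thus $z$ stays in a compact subset of
$Z$ and $\dot z$ is bounded. Moreover, $z$ is $C^2$ in space, and $z$, $\nabla z$ are
Lipschitz in $(t,x)$.

Equation \eqref{sch-c} reads
\[
\theta\eta_\theta\,\dot\theta=\dv(\kappa\nabla\theta)+\xi_n
-\theta(\partial_z\eta\cdot\dot z+\eta\dv v).
\]
The last term is at most $C\theta(1+\theta^\alpha)$ in modulus, and
$\frac1n\le\xi_n\le C(1+\theta^{1+\alpha})$. As
$\theta\eta_\theta\ge c\theta^\alpha$, a small positive constant is a subsolution and
$C{\rm e}^{Ct}$ is a supersolution for large $C$. Between them, this is a uniformly
parabolic scalar quasilinear equation with H\"older coefficients and quadratic growth
in $\nabla\theta$. It has a unique classical solution, with Schauder estimates
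\cite[Ch.~V, \S\S6,\,8]{LSU}.

Insert $u,z,\theta$ into all terms of \eqref{sch-b} except $\partial_tv$, and solve
for a new $u$. The mass matrix is uniformly positive definite. The pointwise bounds
on $z$ and $\theta$ depend on $u$ only through $\sup|u|$. So the new $u$ has a
Lipschitz constant $\ell$ that is independent of that of the old one. For
$t_*\le1/\ell$ we obtain a self-map of the compact convex set of $\ell$-Lipschitz
functions with the given initial value. It is continuous in the uniform norm, by the
above estimates and uniqueness. Schauder's theorem gives a fixed point.

By Step 1 and $\dim V_n<\infty$, $\nabla v$ is bounded in $L^1(L^\infty)$ on the
interval of existence. So $z$ stays in a compact subset of $Z$, and the kinetic energy
bounds $u$. Hence the solution continues to all of $I$. This proves (i).

\step{Step 3: Slow sequences and inertia}
From now on, $(z_n,v_n,\theta_n)$ is a sequence of one of two kinds.
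\begin{itemize}
\item[(A)] Solutions of \eqref{sch}, with $\eps_n=\eps$ fixed and $n\to\infty$. Here
$z_0$ stands for $z_0^\eps$, and constants may depend on $\eps$.
\item[(B)] $\eps_n$-solutions with $\eps_n\to0$ that satisfy \eqref{class} and
\eqref{est-eps} uniformly. Here we put $u_n=v_n$, and $\eps=0$ in all limit formulas.
\end{itemize}
We pass to subsequences freely. In both cases $\Sigma_n':=\Sigma_n+p(z_n)\mathbb I$ is
bounded in $L^2(Q)$. In case (A), so is $p(z_n)$. By \eqref{est-eps}, the force
$k_n=\varrho_ng-\eps_n\varphi(z_n)\varrho_nv_n$ is bounded in $L^q(Q)$ for some $q>1$.

Let $\bar\varrho$, $v$, $k$ be the weak limits of $\varrho_n$, $v_n$, $k_n$. The
sequences $\varrho_n$ and $\varrho_nv_n$ are bounded in
$L^\infty(I;L^{2\gamma/(\gamma+1)})$, and their Fourier coefficients are
equicontinuous in time. Since $2\gamma/(\gamma+1)>6/5$, they converge strongly in
$C(I;W^{1,r}(\Omega)^*)$ for $r\le2$ close to $2$. Pairing with $v_n$ identifies the
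limits:
\begin{equation}\label{mom-conv}
\varrho_nv_n\to\bar\varrho v\ \text{ in }C(I;W^{1,r}(\Omega)^*),\qquad
\varrho_nv_n\otimes v_n\to\bar\varrho v\otimes v\ \text{ in distributions}.
\end{equation}

Let $R_{ij}=\partial_i\partial_j\Delta^{-1}$, with symbol zero at the zero frequency.
The letter $M$ stands for any of the $R_{ij}$ and, in case (A), also for $J_n$ or
$N_n$. These operators are uniformly bounded on $L^q$ for $1<q<\infty$. We need two
known facts.

First, the DiPerna--Lions chain rule \cite{DL}. Let $v\in L^2(I;H^1)$, let a
vector-valued $f$ lie in $L^\infty(I;L^q)$ for all $q<\infty$, and let
$\dot f\in L^r(Q)$ for some $r>1$. If $\Psi\in C^1$ has a polynomially bounded
gradient, then $\Psi(f)$ has the convective derivative $\nabla\Psi(f)\cdot\dot f$ and
the initial value $\Psi(f(0))$.

Second, the commutator estimate
\begin{equation}\label{calderon}
\|\nabla(a\,Mf-M(af))\|_{L^r}\le C\|a\|_{H^1}\|f\|_{L^q},\qquad
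\tfrac1r=\tfrac12+\tfrac1q,\quad 2<q<\infty .
\end{equation}
For $R_{ij}$ this is Calder\'on's theorem \cite[Thm.~1]{Cal}. It passes to the torus
by a partition of unity, because the periodic and the Euclidean kernels differ locally
by a smooth function. The operators $J_n$ and $1-N_n$ are convolutions with kernels
$n^3\vartheta(n\,\cdot)$, $\vartheta$ a Schwartz function. For them \eqref{calderon}
follows, uniformly in $n$, from
$\|a-a(\cdot-x)\|_{L^2}\le|x|\,\|\nabla a\|_{L^2}$.

We call a sequence $(f_n)$ {\it slow} if it is bounded in $L^\infty(I;L^q)$ for all
$q<\infty$ and if $\dot f_n$, formed with $v_n$, is bounded in $L^2(I;L^r)$ for all
$r<2$. Fixed smooth functions are slow. By \eqref{renorm} and \eqref{est-eps}, so is
$h_n(z_n)$ whenever the $h_n$ are admissible with a common constant. By the chain
rule, sums, products, and arctangents of slow sequences are slow. Finally,
{\it if $f_n$ is slow, then so is $Mf_n$}. This follows from \eqref{calderon}, since
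the convective derivative of $Mf_n$ equals
\[
M(\dot f_n+f_n\dv v_n)+\dv\big(v_nMf_n-M(v_nf_n)\big)-(Mf_n)\dv v_n .
\]

A weakly convergent slow sequence converges weakly in $L^q(\Omega)$ uniformly in time,
by the Arzel\`a--Ascoli theorem. For smooth $\zeta$, the commutator $[\zeta,R_{ij}]$
is compact on $L^q(\Omega)$, while $[\zeta,J_n]$ and $[\zeta,N_n]$ have norms
$O(1/n)$. Hence, for such a sequence,
\begin{equation}\label{local}
\zeta Mf_n-M(\zeta f_n)\quad\text{converges strongly in $L^q(Q)$ for all $q<\infty$.}
\end{equation}
The same holds for products of the operators $M$.

Now let $y_n\rightharpoonup y$ be vector fields with zero spatial mean, supported in a
fixed compact subinterval of $(0,T)$, such that $\nabla y_n$ is slow. We claim that
\begin{equation}\label{inertia}
\mathcal I_n(y_n):=\int_Q\varrho_nv_n\cdot\dot y_n+k_n\cdot y_n\ \to\
\mathcal I(y):=\int_Q\bar\varrho v\cdot\dot y+k\cdot y .
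\end{equation}
The compact embedding $W^{1,q}\subset C$, $q>3$, gives $y_n\to y$ uniformly. Thus
$\dot y_n\to\dot y$ in distributions. The gradient of $\dot y_n$ is the convective
derivative of $\nabla y_n$ plus $\nabla y_n\nabla v_n$. The mean of $\dot y_n$ is
$\int_\Omega(\nabla y_n)v_n$. So $\dot y_n$ is bounded in $L^2(I;W^{1,r})$ for all
$r<2$, and \eqref{inertia} follows from \eqref{mom-conv}.

In particular, $\partial_ty_n$ and $\partial_ty$ lie in $L^2(I;L^s)$ for all $s<6$.
Since also $\varrho_nv_n\otimes v_n\in L^2(I;L^q)$ for some $q>1$, mollification shows
that $y_n$ is a legitimate test function:
\begin{equation}\label{tested}
\text{(A)}\ \ \int_Q\Sigma_n:J_n\nabla y_n+\nabla u_n:N_n^2\nabla y_n
=\mathcal I_n(J_ny_n),\qquad
\text{(B)}\ \ \int_Q\Sigma_n:\nabla y_n=\mathcal I_n(y_n).
\end{equation}

\step{Step 4: Uniform integrability of the pressure}
Only case (B) needs a proof. Along any subsequence, take any numbers
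$\ell_n\to\infty$, and put
\[
f_n=h_n(z_n),\qquad
h_n=\omega(2\varrho/\varrho_*)\,\omega(\varphi/\ell_n)\,\frac p{1+\varphi}.
\]
The $h_n$ are admissible with a common constant. So $f_n$ is slow, and $f_n\to0$ in
$L^\infty(I;L^q)$ for all $q<\infty$. Use $y_n=\zeta(t)\nabla\Delta^{-1}f_n$ in
\eqref{tested}, with $0\le\zeta\in C_c^\infty(0,T)$. The right-hand side tends to zero
by \eqref{inertia}. So do the terms containing $\Sigma_n'$ or the mean of $f_n$. What
remains is $\int_Q\zeta\,p(z_n)f_n\to0$, with a nonnegative integrand.

By the Cauchy--Schwarz inequality and the $L^1$-bound on $\varphi(z_n)$, the integral
of $\zeta|p(z_n)|$ over $\{\varphi(z_n)\ge2\ell_n,\ \varrho_n\ge\varrho_*\}$ tends to
zero. Now $p$ is bounded for $\varrho\le\varrho_*$, we have $|p|\le C\varphi$, and
$p(z_n)$ is bounded in $L^\infty(I;L^1)$. As $\ell_n$ and $\zeta$ were arbitrary,
$p(z_n)$ is uniformly integrable on $Q$.

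\step{Step 5: Young measures and convergence of the temperature}
The function $\varrho/(1+\varrho)$ and the components of
\[
b(z)=\frac\varrho{1+\varrho}\,\frac E{\sqrt{1+|E|^2}}
\]
are admissible, and together they determine $z$. Let $\mathfrak S$ be the smallest set
of sequences that contains $1$, $\varrho_n/(1+\varrho_n)$, and the components of
$b(z_n)$, and is closed under rational linear combinations, products, $\arctan$, and
the operators $M$. It is countable and consists of slow sequences. Let $\mathfrak G$
consist of the components of $\nabla u_n$ and their images under products of the
operators $M$. It contains the components of $\nabla v_n$.

The sequences in $\mathfrak S\cup\mathfrak G$, together with $\varrho_n$,
$\sqrt{G(\varrho_n)}E_n$, and $\ln\theta_n$, form a countable family. Each is bounded
in $L^1(Q)$. We apply the fundamental theorem on Young measures \cite{Ball}, a
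diagonal argument, and Kolmogorov's extension theorem. This gives probability measures
$\nu=\nu_{t,x}$ on $\R^{\mathbb N}$ with the following property. If a continuous
function of finitely many of the sequences is uniformly integrable, then its weak limit
is its $\nu$-expectation. For nonnegative lower semicontinuous functions, Fatou's
inequality holds.

We write $\av\cdot$, $\Var$, $\Cov$, and $\|\cdot\|$ for the expectation, variance,
covariance, and norm in $L^2(\nu)$. A sequence with its index dropped denotes the
corresponding random variable. The exception is $\nabla v_n$, whose random variable is
called $L$, so that $\av L=\nabla v$. The random state is $z=(\varrho,E)$, again with
$E=0$ where $\varrho=0$. By our assumptions near vacuum, the functions
\begin{equation}\label{list}
\mathscr T_0,\ \mathscr T_1,\ \phi,\ \eta,\ \mathbb D,\ \kappa,\ \varrho\varphi,
\qquad\text{and}\qquad h,\ F_h,\ S_h\ \text{ for admissible }h
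\end{equation}
are continuous in $(\varrho,\sqrt GE,\ln\theta)$ up to $\varrho=0$, and $\varphi$ is
lower semicontinuous. In particular,
\begin{equation}\label{moments}
\av{\varphi+\eps\varphi^2+|L|^2+|\Sigma'|^2}\in L^1(Q).
\end{equation}

Let $\chi\in C^1(\R)$ be bounded with a bounded derivative. Then $\chi(\ln\theta_n)$
is bounded in $L^2(I;H^1)$. For $h\in C_c^1(Z)$, the slow sequence $h(z_n)$ is compact
in $L^2(I;H^{-1})$. Hence $\Cov(h(z),\chi(\ln\theta))=0$ a.e. Using countably many $h$
and $\chi$, we see that $z$ and $\theta$ are independent for a.a.\ $(t,x)$.

The entropies $\eta_n$ are bounded in $L^2(Q)\cap L^\infty(I;L^1)$, and the fluxes in
\eqref{entropy} are bounded in $L^1(Q)$. The entropy production is a nonnegative
measure of bounded mass. So $\partial_t\eta_n$ is a bounded sequence of
$H^{-3}$-valued measures. By the generalized Aubin--Lions theorem
\cite[Cor.~7.9]{RouB}, $\eta_n$ is compact in $L^2(I;H^{-1})$. With independence, this
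gives
\[
0=\Cov\big(\eta(z,\theta),\arctan\ln\theta\big)
=\Cov\big(\tilde\eta(\theta),\arctan\ln\theta\big),\qquad
\tilde\eta(s):=\av{\eta(z,s)}.
\]
Both functions of $\theta$ on the right are strictly increasing, so $\theta$ is
$\nu$-a.s.\ constant. Thus $\theta_n\to\theta>0$ in $L^1(Q)$. The delayed temperatures
of case (A) have the same limit, so the delay does not affect weak limits.

\step{Step 6: The force balance for the oscillations}
We work at a point $(t,x)$ outside a null set, which is harmless because only
countably many identities are needed. Let $\mathcal S$ be the $\sigma$-algebra
generated by the variables in $\mathfrak S$. The state $z$ is $\mathcal S$-measurable.
Let $\mathcal H$ be the space of $\mathcal S$-measurable elements of $L^2(\nu)$ with
zero expectation, and let $X\mapsto\widehat X$ be the orthogonal projection onto it.

The uniformly bounded members of $\mathfrak S$ form an algebra that generates
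$\mathcal S$. By the monotone class theorem, their projections are dense in
$\mathcal H$. For the same reason, an integrable $\mathcal S$-measurable function
orthogonal to all of them vanishes.

Let $f\in\mathfrak S$, $X\in\mathfrak S\cup\mathfrak G$, and let $\zeta$ be smooth.
Then
\[
\int_Q\zeta\,(X_nMf_n-f_nMX_n)=\int_QX_n\big(\zeta Mf_n-M(\zeta f_n)\big).
\]
By \eqref{local}, the right-hand side converges to the same expression for the weak
limits, with $J_n,N_n$ replaced by $1,0$. Therefore
\begin{equation}\label{symm}
\Cov(Mf,X)=\Cov(f,MX).
\end{equation}
The spatial mean of a slow sequence converges strongly, and $\sum_{ij}R_{ij}^2$ is the
identity minus the mean. So \eqref{symm} gives $\sum_{ij}\Var(R_{ij}f)=\Var f$, and
likewise $\Var(Jf)+\Var(Nf)=\Var f$.

Hence the maps $\widehat f\mapsto\widehat{Mf}$ extend to commuting self-adjoint
contractions $\mathsf R_{ij},\mathsf J,\mathsf N$ on $\mathcal H$. They inherit the
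relation $\mathsf R_{jk}\mathsf R_{il}=\mathsf R_{ik}\mathsf R_{jl}$. By
\eqref{symm}, $\widehat{MX}=\mathsf M\widehat X$ also for $X\in\mathfrak G$. For a
matrix $A$, put $(\mathcal PA)_{ij}=\sum_kR_{jk}A_{ik}$ and
$R:A=\sum_{ij}R_{ij}A_{ij}$, and define $\mathsf P$ and $\mathsf R:A$ analogously.
The operator $\mathcal P$ is the projection onto gradients. We set
\[
H:=\widehat L .
\]
Then $\mathsf PH=H$ and $\tr H=\mathsf R:H$. For every $\mathcal S$-measurable matrix
$A\in L^2(\nu)$,
\begin{equation}\label{condexp}
\av{A:L}=\av A:\nabla v+\av{A:H}.
\end{equation}
Furthermore,
$\av{H:H^\top}=\sum\av{\mathsf R_{jk}H_{ik}\,\mathsf R_{il}H_{jl}}
=\|\mathsf R:H\|^2\ge0$. This gives a pointwise Korn inequality:
\begin{equation}\label{korn}
\|H\|^2\le2\|\sym H\|^2 .
\end{equation}
We claim that
\begin{equation}\label{cell}
\Var p\in L^1(Q)\qquad\text{and}\qquad\av{\Sigma:H}\le0\ \text{ a.e.\ in }Q.
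\end{equation}

By Step 4 and \eqref{mom-conv}, the limit momentum equation
$\int_Q\av\Sigma:\nabla y=\mathcal I(y)$ holds for smooth $y$ with compact support in
time. In case (A) one first takes trigonometric polynomials in $x$. By mollification,
it holds for the limits $y$ of Step 3, provided in case (B) that $\dv y$ is bounded.
Below, $\zeta\in C_c^\infty((0,T)\times\Omega)$, and $A$ is a matrix with entries in
$\mathfrak S$.

{\it Case} (A). The first claim follows from \eqref{moments}. Take
$\nabla y_n=\mathcal P(\zeta A_n)$ in \eqref{tested}. By \eqref{inertia}, the
right-hand side tends to $\int_Q\av\Sigma:\nabla y$. By \eqref{local}, the left-hand
side tends to the same integral plus
$\int_Q\zeta\,[\Cov(\Sigma,J\mathcal PA)+\Cov(\nabla u,N^2\mathcal PA)]$. As $\zeta$
is arbitrary,
\[
\av{\Sigma:\mathsf{JP}\widehat A}
+\av{\widehat{\nabla u}:\mathsf N^2\mathsf P\widehat A}=0 .
\]
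By density we may take $\widehat A=\widehat{\nabla u}=\mathsf P\widehat{\nabla u}$.
Since $H=\mathsf J\widehat{\nabla u}$, we get
$\av{\Sigma:H}=-\|\mathsf N\widehat{\nabla u}\|^2\le0$.

{\it Case} (B). First take $y_n=\nabla\Delta^{-1}(\zeta f_n)$ with a uniformly bounded
$f\in\mathfrak S$. Then $\dv y_n$ is $\zeta f_n$ minus its mean. It is uniformly
bounded, so Step 4 lets us pass to the limit in the pressure term. The same comparison
gives $\Cov(p,f)=\av{(\mathsf R:\widehat{\Sigma'})f}$. Since $p$ is
$\mathcal S$-measurable,
\begin{equation}\label{flux}
p-\av p=\mathsf R:\widehat{\Sigma'}\qquad\nu\text{-a.s.}
\end{equation}
With \eqref{moments}, this proves $\Var p\in L^1(Q)$. Next take the solenoidal fields
with $\nabla y_n=\mathcal P(\zeta A_n)-R\,(R:\zeta A_n)$. The pressure drops out, and
we get
$\av{\widehat{\Sigma'}:(\mathsf P\widehat A-\mathsf R\,(\mathsf R:\widehat A))}=0$.
By density we may take $\widehat A=H$. In view of \eqref{flux}, the result is
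$\av{\Sigma':H}=\av{p\tr H}$. This proves \eqref{cell}.

We record two consequences. First,
\begin{equation}\label{varrho}
\Var\varrho\in L^1(Q).
\end{equation}
If $\gamma\ge2$ or $\eps>0$, then even $\av{\varrho^2}\in L^1(Q)$. Otherwise the
material is a fluid, $p=c\varrho^\gamma$, and we use
$|\varrho-\varrho'|\le1+|\varrho^\gamma-\varrho'^\gamma|$.

Second, \eqref{condexp} with $A=\mathbb D\sym H$ gives
$\av{\mathbb D\sym L:H}=\av{\mathbb D(e(v)+\sym H):\sym H}$. We insert this into
\eqref{cell} and use \eqref{korn} and $\av H=0$. For every nonrandom $\bar z\in Z$,
\begin{equation}\label{key}
\av{\mathscr T_0:H}+c\|H\|^2\le
C\|\mathscr T_1(z,\theta)-\mathscr T_1(\bar z,\theta)\|^2
+C|\nabla v|^2\,\|\mathbb D(z,\theta)-\mathbb D(\bar z,\theta)\|^2 .
\end{equation}

\step{Step 7: Transport of the averages}
For a function $h$ of the state put, with $S_h$ from \eqref{Sh},
\begin{equation}\label{Lh}
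\mathcal L[h]:=\av{F_h:L}-\av h\dv v-\av{S_h}
=\av{B_h}:\nabla v+\av{F_h:H}-\av{S_h}.
\end{equation}
The second equality is \eqref{condexp}. Let $h$ be admissible. Since $h(z_n)$ is
compact in $L^2(I;H^{-1})$, we can pass to the limit in \eqref{renorm}. Thus $\av h$
has the convective derivative $\mathcal L[h]\in L^2(Q)$ and the initial value
$h(z_0)$.

We need a version of this for two unbounded functions. Given $w_0>0$, let $\lambda$ be
smooth and convex, with $\lambda=0$ on $(-\infty,w_0]$ and $\lambda'=1$ on
$[w_0+1,\infty)$. Put $\varphi^\sharp=P+\lambda(w)$. Then
\begin{equation}\label{sharp}
F_{\varphi^\sharp}-\mathscr T_0=(\lambda'(w)-1)F_w+(\lambda(w)-w\lambda'(w))\mathbb I
\quad\text{is smooth and bounded on $Z$.}
\end{equation}

{\it Claim.} Let $h=(h_1,\dots,h_m)$ be admissible. Let
$\Psi(r,s,a)\in C^1(\R\times\R\times\R^m)$ be such that $\Psi$, $\nabla\Psi$, and
$s\Psi_s$ are bounded for bounded $a$. Suppose that
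$\nabla\Psi(\cdot,\cdot,\av h)\equiv0$ outside a measurable set $Q_0\subset Q$, and
that $\nu(\varphi\le C)\ge c$ on $Q_0$. Then, with $\Psi$ and its derivatives
evaluated at $(\bar\varrho,\av{\varphi^\sharp},\av h)$,
\begin{multline}\label{chain}
\int_Q\Psi-T\int_\Omega\Psi\big(\varrho_0,\varphi^\sharp(z_0),h(z_0)\big)\\
=\int_Q(T-t)\Big(\Psi\dv v+\Psi_r\mathcal L[\varrho]
+\Psi_s\mathcal L[\varphi^\sharp]+\Psi_a\cdot\mathcal L[h]\Big).
\end{multline}

To prove it, note that on $Q_0$ both $p$ and $\varrho$ are bounded with probability at
least $c$. Hence $\av{p^2+\varrho^2}\le C(1+\Var p+\Var\varrho)$ there. By
\eqref{moments}, \eqref{cell}, \eqref{varrho}, and \eqref{sharp},
\begin{equation}\label{dom}
\av{|F_{\varphi^\sharp}|^2+\varrho^2}\in L^1(Q_0).
\end{equation}
Let $\tau_k(s)=k\tau(s/k)$, where $\tau$ is smooth and concave, $\tau(s)=s$ for
$s\le1$, and $\tau$ is constant for $s\ge2$. The functions $\tau_l(\varrho)$ and
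\[
h_{kl}=\tau_l(\varrho)\,\tau_k(\varphi^\sharp/\varrho)
\]
are admissible. Indeed, where $\tau_k'(\varphi^\sharp/\varrho)\ne0$, both $\varrho$ and
$w$ are bounded and $\lambda'(w)\le C\sqrt{\lambda(w)}\le C\sqrt{k\varrho}$. So the
chain rule gives \eqref{chain} with $\tau_l(\varrho)$ and $h_{kl}$ in place of
$\varrho$ and $\varphi^\sharp$. A direct computation shows
\[
F_{\tau_l(\varrho)}=(\tau_l-\varrho\tau_l')\mathbb I,\qquad
F_{h_{kl}}=\frac{\tau_l(\varrho)}\varrho\,
\tau_k'\Big(\frac{\varphi^\sharp}\varrho\Big)F_{\varphi^\sharp}
+\tau_k\Big(\frac{\varphi^\sharp}\varrho\Big)F_{\tau_l(\varrho)} .
\]
Also $|S_{\tau_l(\varrho)}|+|S_{h_{kl}}|\le C(1+\varphi+\eps\varphi^2)$, uniformly in
$k$ and $l$.

Let $l\to\infty$ first. We have $|F_{\tau_l(\varrho)}|\le C\varrho$,
$F_{\tau_l(\varrho)}\to0$, and $h_{kl}\le2k\varrho$. Dominated convergence applies by
\eqref{dom} and \eqref{moments}. Then let $k\to\infty$. Now
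$|F_{h_{k\infty}}|\le|F_{\varphi^\sharp}|$, and the term
$\Psi_s\av{h_{k\infty}}\dv v$ is dominated because $s\Psi_s$ is bounded. This proves
the claim.

\step{Step 8: Absence of oscillations when $\gamma\ge2$ or $\eps>0$}
Let $\mathcal O\subset Q$ be the set where $z$ is not $\nu$-a.s.\ constant. On
$\mathcal O$ we have $\bar\varrho>0$. We show that $|\mathcal O|=0$.

The map $z\mapsto(\varrho,b(z))$ is a diffeomorphism of $Z$ onto
$\{(r,a):r>0,\ |a|<r/(1+r)\}$. Where $\bar\varrho>0$, Jensen's inequality gives
$|\av b|<\av{\varrho/(1+\varrho)}\le\bar\varrho/(1+\bar\varrho)$. So there is a unique
$\bar z=(\bar\varrho,\bar E)\in Z$ with $b(\bar z)=\av b$. We define
\begin{gather*}
d(z)=P(\varrho)-P(\bar\varrho)-P'(\bar\varrho)(\varrho-\bar\varrho)
+\lambda(w(z))+|b(z)-\av b|^2,\\
\delta=\av d=\av{\varphi^\sharp}-P(\bar\varrho)+\av{|b|^2}-|\av b|^2 .
\end{gather*}
Fix a compact $K\subset Z$ and take $w_0=1+\max_Kw$. There are $\sigma_1,c>0$ such
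that, for all $\bar z\in K$,
\begin{equation}\label{coerc}
\begin{aligned}
&\lambda(w)=0\ \text{ and }\ d\ge c|z-\bar z|^2&&\text{if }|z-\bar z|\le\sigma_1,\\
&d\ge c(1+\varphi)&&\text{otherwise, including at vacuum.}
\end{aligned}
\end{equation}
The second line combines $d\ge c$ with $d\ge\frac12\varphi-C$. Thus a function that is
at most $C|z-\bar z|^2$ near $\bar z$, and at most $C(1+\varphi)$ everywhere, has
expectation at most $C\delta$. With this rule we prove that
\begin{equation}\label{gronwall}
\mathcal L[d]\le C_K\,\Gamma\,\delta\quad\text{where }\bar z\in K,\qquad
\Gamma:=1+\bar\varrho^\gamma+\theta^{2+2\alpha}+|\nabla v|^2\in L^1(Q).
\end{equation}
Here $\bar z$ is held fixed in $\mathcal L[d]$. Additive constants in $d$ contribute
nothing, because $\av H=0$. We estimate the three terms on the right of \eqref{Lh}.

(a) The part of $d$ containing $P$ contributes $-\gamma(\av P-P(\bar\varrho))\mathbb I$
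to $\av{B_d}$. The function $B_{\lambda(w)}$ vanishes near $\bar z$ and is bounded by
$C(1+\varphi)$. The last part contributes
$2\sum_i\av{(b_i-\av{b_i})(B_{b_i}(z)-B_{b_i}(\bar z))}$, and $B_{b_i}$ is smooth and
bounded. Hence $|\av{B_d}|\le C\delta$.

(b) The part containing $P$ contributes
$-\eps\varphi\varrho\,(P'(\varrho)-P'(\bar\varrho))$ to $-S_d$. Add
$\eps\varphi(\bar z)\bar\varrho P''(\bar\varrho)(\varrho-\bar\varrho)$, whose
expectation is zero. The sum is quadratic near $\bar z$ and bounded above by
$C(1+\varphi)$. Next, $-S_{\lambda(w)}\le C\lambda'(w)(1+w)$, which vanishes near
$\bar z$. The last part is treated as in (a), since $S_{b_i}$ is bounded by
$C(1+\varphi)$ and is locally Lipschitz in $z$, uniformly in $\theta$, by
\eqref{ass-R}. Hence $-\av{S_d}\le C\delta$.

(c) By \eqref{sharp}, $F_d-\mathscr T_0$ is bounded and is Lipschitz near $\bar z$.
Thus $\av{F_d:H}\le\av{\mathscr T_0:H}+C\sqrt\delta\,\|H\|$. By \eqref{ass-phi},
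\eqref{ass-D}, and \eqref{coerc}, the right-hand side of \eqref{key} is at most
$C\Gamma\delta$. Young's inequality gives $\av{F_d:H}\le C\Gamma\delta$. This proves
\eqref{gronwall}.

Now fix $0\le h\in C_c^1(Z)$ and a nonnegative $\zeta\in C^1(\R)$ that vanishes on
$(-\infty,\sigma_0]$, $\sigma_0>0$. Let $K$ be a compact neighbourhood of
${\rm supp}\,h$. On $Q_0=\{\av h\ge\sigma_0\}$ we have $\nu(z\in{\rm supp}\,h)\ge c$.
Moreover, $d(z)\ge c$ whenever $z\in{\rm supp}\,h$ and $\bar z\notin K$. So there is
$\delta_0>0$ such that, on $Q_0$, the inequality $\delta<\delta_0$ implies
$\bar z\in K$. In particular, $Q_0\cap\{\delta>0\}=Q_0\cap\mathcal O$.

For $0<2\sigma<\delta_0$ and $\ell>\max_KP$, we apply \eqref{chain} to
\[
\Psi=\zeta(\av h)\;\omega\Big(\frac1\sigma
\big(\av{\varphi^\sharp}-\tau_\ell(P(\bar\varrho))+\av{|b|^2}-|\av b|^2\big)\Big).
\]
The truncation $\tau_\ell$ ensures the bounds required in the claim. It changes neither
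the value nor the gradient of $\Psi$ at our arguments, since on $Q_0$ either
$\bar z\in K$ or the argument of $\omega$ exceeds $2$. The initial value of $\Psi$ is
zero. By linearity of $\mathcal L$,
\[
\int_Q\zeta\,\omega\Big(\frac\delta\sigma\Big)=\int_Q(T-t)\Big[
\frac\zeta\sigma\,\omega'\Big(\frac\delta\sigma\Big)\mathcal L[d]
+\omega\Big(\frac\delta\sigma\Big)\big(\zeta'\mathcal L[h]+\zeta\dv v\big)\Big].
\]
By \eqref{gronwall}, the first term on the right is at most
$C\int_{Q_0\cap\{\sigma\le\delta\le2\sigma\}}\Gamma$. This tends to zero as
$\sigma\to0$. After this limit, let $\zeta(s)\to s^+$, with $0\le\zeta'\le1$ and
$\zeta'\to1$ on $(0,\infty)$. We obtain
\begin{equation}\label{final}
\int_{\mathcal O}\av h\le T\int_Q\big(\av{F_h:L}-\av{S_h}\big)^+ .
\end{equation}

Finally, take $h=\varrho\,\omega(j\varrho)(1-\omega(\varrho/j))(1-\omega(|E|/j))$ and
let $j\to\infty$. Then $|h|_1\le C\varrho$, $h\to\varrho$, $F_h\to0$, and
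$S_h\to\eps\varphi\varrho\ge0$. The integrands are dominated by
$C\varrho(1+|L|+\eps\varphi)$. Its expectation is integrable, because
$\av{\varrho^2}\in L^1(Q)$ in the present case. So \eqref{final} gives
$\int_{\mathcal O}\bar\varrho=0$, and hence $|\mathcal O|=0$.

\step{Step 9: Absence of oscillations for fluids with $\gamma<2$ and $\eps=0$}
Here $\varphi^\sharp=P$ and $\delta=\av P-P(\bar\varrho)$. Where $\bar\varrho>0$, put
$\delta_1=\av P/P(\bar\varrho)-1$. We have
\[
\mathcal L[\varrho]=-\bar\varrho\dv v,\qquad
\mathcal L[P]=-\gamma\av P\dv v+\av{\mathscr T_0:H}.
\]
So, in \eqref{chain}, the derivative of $\delta_1$ is
$\av{\mathscr T_0:H}/P(\bar\varrho)$.

With $s=\varrho/\bar\varrho$, we have $\delta_1=\av{s^\gamma-1-\gamma(s-1)}$. The
function under the expectation is comparable to $(s-1)^2$ on $[\frac12,2]$ and to
$1+s^\gamma$ elsewhere. Hence the global bounds on $|\mathscr T_1|_1$ and
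$|\mathbb D|_1$ turn \eqref{key} into $\av{\mathscr T_0:H}\le C\Gamma\delta_1$, with
$C$ independent of $\bar\varrho$.

We also need $\delta\in L^2(Q)$. With $m=\av P>0$, the inequality
$(P/m)^{1/\gamma}\ge1-|P-m|/m$ and Bernoulli's inequality give
$P(\bar\varrho)\ge m-\gamma\av{|P-m|}$. Thus $\delta\le C(\Var p)^{1/2}$, which lies
in $L^2(Q)$ by \eqref{cell}.

Let $\zeta(r)=r\,\omega(jr)(1-\omega(r/\ell))$ with $j,\ell\ge1$, and apply
\eqref{chain} to $\Psi=\zeta(\bar\varrho)\omega(\delta_1/\sigma)$. To meet the
hypothesis of the claim, multiply $\Psi$ by
$1-\omega(\av{\tau_{8\ell}(\varrho)}/(2\ell))$. This factor equals $1$, with zero
derivative, where $\bar\varrho\le2\ell$. On its support,
$\nu(\varrho\le8\ell)\ge\frac12$. Since $|\zeta-r\zeta'|\le C/j+Cr1_{\{r\ge\ell\}}$
and $\omega(s)\le s^+$, we get
\[
\int_Q\zeta(\bar\varrho)\,\omega\Big(\frac{\delta_1}\sigma\Big)\le
\frac Cj\int_Q|\dv v|
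+\frac C\sigma\int_{\{\bar\varrho\ge\ell\}}\delta\,|\dv v|
+Cj^{\gamma-1}\int_{\{\sigma\le\delta_1\le2\sigma\}}\Gamma .
\]
Let $\ell\to\infty$, then $\sigma\to0$, and then $j\to\infty$. Again
$\int_{\mathcal O}\bar\varrho=0$, so $|\mathcal O|=0$.

\step{Step 10: Limit passage}
Now $z$ and $\theta$ are nonrandom. Along a subsequence, $\varrho_n\to\varrho$ and
$\theta_n\to\theta$ a.e., and $E_n\to E$ a.e.\ on $\{\varrho>0\}$. All functions in
\eqref{list} converge in measure on the whole of $Q$. In particular,
$\av\Sigma=\mathscr T+\mathbb De(v)$, and Step 7 gives \eqref{renorm}.

In case (A), $(\varphi(z_n)\varrho_n)^{1/2}$ converges strongly in $L^2(Q)$, and
$(\varphi(z_n)\varrho_n)^{1/2}v_n$ converges weakly there, by \eqref{est-eps}. This
identifies the damping terms. In case (B) they tend to zero in $L^1(Q)$. With
\eqref{mom-conv}, we obtain the mass and momentum equations with their initial values.

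By \eqref{interp}, $\sqrt{\kappa_n}\to\sqrt\kappa$ strongly in $L^2(Q)$. Hence
$\sqrt{\kappa_n}\nabla\ln\theta_n\rightharpoonup\sqrt\kappa\nabla\ln\theta$ in
$L^2(Q)$, and the conductive entropy flux converges weakly in $L^1(Q)$. The product
$\eta_nv_n$ converges in distributions, because $\eta_n\to\eta$ in $L^2(I;H^{-1})$.
The viscous part of the entropy production is lower semicontinuous by Egorov's theorem
and convexity. The creep part is lower semicontinuous by Fatou's lemma. This proves
\eqref{entropy}.

For the energy in case (A), the term $(\psi_E:\mathscr R_n)^-$ in \eqref{en-n} is
bounded in $L^2(Q)$ by \eqref{en-err}. It vanishes where $\varrho_n\le\varrho_*$,
since there $\psi_E$ does not depend on $\theta$. It tends to
$(\psi_E:\mathscr R)^-=0$ in measure on $\{\varrho>0\}$. So it tends to zero in
$L^1(Q)$. By \eqref{en-err}, the damping increases the energy by at most $C\eps$. In
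both cases, the kinetic energy converges by \eqref{mom-conv}, $\phi+\theta\eta$
converges in $L^1(Q)$, and Fatou's lemma applies to $\varphi$. Integrating against
nonnegative functions of time gives \eqref{energy}, with the error $C\eps$ in case
(A).

The bounds \eqref{class} and \eqref{est-eps} pass to the limit by lower
semicontinuity. Thus case (A) produces $\eps$-solutions with bounds independent of
$\eps$. Case (B), applied to them, produces a weak solution. This proves (ii) and
(iii).
\end{proof}

\begin{remark}[{\sl General constitutive laws}]\label{rem-general}
Let $K\subset Z$ be compact and rotation invariant, and let $0<\theta_1<\theta_2$. Let
$\psi^0$ be any smooth isotropic function with $\psi^0_{\theta\theta}<0$ near
$K\times[\theta_1,\theta_2]$. Take an isotropic cut-off $\chi$ that equals $1$ near
this set, and put
\[
\eta_\theta=-\chi\,\psi^0_{\theta\theta}+(1-\chi)A\,\theta^{\alpha-1}.
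\]
Integrate twice from $\theta_1$, starting from cut-offs of $\psi^0-\varphi$ and
$-\psi^0_\theta$ as the values of $\phi$ and $\eta$. For small $\varrho_*$, the
resulting $\psi$ satisfies our assumptions and equals $\psi^0$ near
$K\times[\theta_1,\theta_2]$. For large $A$, all data with values in this set satisfy
the entropy condition in \eqref{ass-data}. Positive $\mathbb D$ and $\kappa$, and a
dissipative $\mathscr R$, are extended by cut-offs too. Thus multi-well energies,
non-monotone pressures, and shear moduli that soften with temperature are covered. We
do not claim that the solution stays in the given range.
\end{remark}

\begin{remark}[{\sl Impermeable walls}]\label{rem-box}
Suppose the constitutive laws respect reflections in the coordinate planes. Extend
data given on $(0,\frac12)^3$ by reflection. Step 2 can be carried out among symmetric
functions, and the limits remain symmetric. Test functions on the cube, tangential in
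the case of the momentum equation, extend by reflection to Lipschitz functions. So the
restriction is a weak solution in the cube with $v\cdot n=0$, free slip, and thermal
insulation. These are the boundary conditions of \cite{Rou} without the multipolar
terms and without heat exchange.
\end{remark}

\begin{remark}[{\sl Navier--Stokes--Fourier fluids}]\label{rem-nsf}
For $\mathbb E=\{0\}$, Theorem~\ref{thm} gives weak solutions for all $\gamma>\frac32$,
with a bounded coercive viscosity tensor $\mathbb D(\varrho,\theta)$ and a
conductivity $\kappa(\varrho,\theta)$ subject only to the assumptions of Section~4.1.
No relation between shear and bulk viscosity is needed, and neither is monotonicity of
the pressure. One example is
$\psi=a_0\varrho^{5/3}-a_1\varrho^{1/3}\theta^2-a_2\theta^4$ with $a_i>0$, which
describes a degenerate Fermi gas with radiation. Here $\alpha=3$ and
$\beta\ge\frac{16}3$. The value $\beta=3$, treated in \cite{FN} for density-independent
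coefficients, is not covered.
\end{remark}

\begin{example}[{\sl A thermally expanding solid with creep}]
With $\gamma\ge2$, $G_0,c_{\rm v}>0$, and $\phi_0,\phi_1\in C_c^\infty(0,\infty)$, let
\[
\psi=a_0\varrho^\gamma+G_0G(\varrho)|E|^2+\phi_0(\varrho)+\theta\phi_1(\varrho)
-\frac{c_{\rm v}}{\alpha(1+\alpha)}\theta^{1+\alpha},\qquad
\mathscr R=m(\theta)\,\psi_E .
\]
The fluidity $m\ge0$ is smooth and bounded. It may follow an Arrhenius law, and $m=0$
gives the Kelvin--Voigt solid. The assumptions on $\psi$ and $\mathscr R$ hold. On any
prescribed compact interval of positive densities, $G$, $G_0$, $\phi_0$, and $\phi_1$
can be chosen so that $\psi$ equals the Hookean energy with thermal expansion from the
closing example of \cite{Rou}, for all shear strains and temperatures. For
$\mathbb D$ and $\kappa$ as in Section~4.1, and for either kinematics, a global weak
solution exists for all data of finite energy and positive mass with
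\[
\frac{c_{\rm v}}\alpha\int_\Omega\theta_0^\alpha>
\int_\Omega\big(\phi_1(\varrho_0)-\min\phi_1\big).
\]
\end{example}

\begin{thebibliography}{99}\small
\bibitem{BFK} R.~Badal, M.~Friedrich, M.~Kru\v z\'\i k: Nonlinear and linearized
models in thermoviscoelasticity. {\it Arch. Ration. Mech. Anal.} 247 (2023).
\bibitem{Ball} J.M.~Ball: A version of the fundamental theorem for Young measures. In:
{\it PDEs and Continuum Models of Phase Transitions}, Springer, 1989.
\bibitem{BB} D.~Bresch, C.~Burtea: Global existence of weak solutions for the
anisotropic compressible Stokes system. arXiv:1907.09171.
\bibitem{BD} D.~Bresch, B.~Desjardins: On the existence of global weak solutions to
the Navier--Stokes equations for viscous compressible and heat conducting fluids.
{\it J. Math. Pures Appl.} 87 (2007).
\bibitem{BJ} D.~Bresch, P.-E.~Jabin: Global existence of weak solutions for
compressible Navier--Stokes equations: thermodynamically unstable pressure and
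anisotropic viscous stress tensor. {\it Ann. of Math.} 188 (2018).
\bibitem{BVY} D.~Bresch, A.~Vasseur, C.~Yu: Global existence of entropy-weak solutions
to the compressible Navier--Stokes equations with non-linear density dependent
viscosities. arXiv:1905.02701.
\bibitem{BFM} M.~Bul\'\i\v cek, E.~Feireisl, J.~M\'alek: On a class of compressible
viscoelastic rate-type fluids with stress-diffusion. arXiv:1810.00271.
\bibitem{BLM} M.~Bul\'\i\v cek, T.~Los, J.~M\'alek: On three-dimensional flows of
viscoelastic fluids of Giesekus type. arXiv:2403.17348.
\bibitem{BLW} M.~Bul\'\i\v cek, T.~Los, J.~Wo\'znicki: On three-dimensional flows of
thermo-viscoelastic fluids of Giesekus type. arXiv:2604.27978.
\bibitem{Cal} A.P.~Calder\'on: Commutators of singular integral operators.
{\it Proc. Natl. Acad. Sci. USA} 53 (1965).
\bibitem{DL} R.J.~DiPerna, P.-L.~Lions: Ordinary differential equations, transport
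theory and Sobolev spaces. {\it Invent. Math.} 98 (1989).
\bibitem{FN} E.~Feireisl, A.~Novotn\'y: {\it Singular Limits in Thermodynamics of
Viscous Fluids}. Birkh\"auser, 2009.
\bibitem{FNP} E.~Feireisl, A.~Novotn\'y, H.~Petzeltov\'a: On the existence of globally
defined weak solutions to the Navier--Stokes equations. {\it J. Math. Fluid Mech.} 3
(2001).
\bibitem{LSU} O.A.~Lady\v zenskaja, V.A.~Solonnikov, N.N.~Ural'ceva: {\it Linear and
Quasi-linear Equations of Parabolic Type}. AMS, 1968.
\bibitem{Lio} P.-L.~Lions: {\it Mathematical Topics in Fluid Mechanics, Vol.~2}.
Oxford Univ. Press, 1998.
\bibitem{LM} P.-L.~Lions, N.~Masmoudi: Global solutions for some Oldroyd models of
non-Newtonian flows. {\it Chinese Ann. Math. Ser. B} 21 (2000).
\bibitem{LP} Y.~Lu, M.~Pokorn\'y: Global existence of large data weak solutions for a
simplified compressible Oldroyd-B model without stress diffusion. {\it Anal. Theory
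Appl.} 36 (2020).
\bibitem{Mas} N.~Masmoudi: Global existence of weak solutions to macroscopic models of
polymeric flows. {\it J. Math. Pures Appl.} 96 (2011).
\bibitem{MR} A.~Mielke, T.~Roub\'\i\v cek: Thermoviscoelasticity in Kelvin--Voigt
rheology at large strains. {\it Arch. Ration. Mech. Anal.} 238 (2020).
\bibitem{RouB} T.~Roub\'\i\v cek: {\it Nonlinear Partial Differential Equations with
Applications}, 2nd ed. Birkh\"auser, 2013.
\bibitem{Rou} T.~Roub\'\i\v cek: Time discretization in convected linearized
thermo-visco-elastodynamics at large displacements. arXiv preprint, 2025.
\bibitem{Tad} E.~Tadmor: Convergence of spectral methods for nonlinear conservation
laws. {\it SIAM J. Numer. Anal.} 26 (1989).
\bibitem{WXY} Y.~Wang, Z.~Xin, Y.~Yuan: Global weak solutions of incompressible
viscoelastic heat-conducting flows. arXiv:2611.38599.
\bibitem{Win} M.~Winkler: Global solvability and stabilization in multi-dimensional
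small-strain nonlinear thermoviscoelasticity. arXiv:2602.05964.
\bibitem{XBM} H.~Xiao, O.T.~Bruhns, A.~Meyers: Logarithmic strain, logarithmic spin
and logarithmic rate. {\it Acta Mech.} 124 (1997).
\end{thebibliography}

\end{document}
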